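# Unitary representations and property (T) for unitary groups of operator algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A$ be a unital C\*-algebra of real rank zero with no finite-dimensional representations, for example an infinite-dimensional factor. We classify all strongly continuous unitary representations of its unitary group in terms of representations of tensor powers of $A$ and $A^{\rm op}$. We deduce that $U(\ell^2)$ has Kazhdan's property (T) in the norm topology, answering a question of Bekka. We also deduce that a II₁ factor has property (T) if and only if its unitary group does, answering a question of Pestov. Finally, we prove the character formula conjectured by Enomoto and Izumi for all such $A$.

## 1. Introduction

Ando, Doucha and Matsuzawa [ADM] proposed Banach–Lie groups as a natural setting for property (T) beyond local compactness. They proved it for the elementary groups $E_n(A)$, $n\ge3$, using the Mautner phenomenon. That tool is unavailable for their other main examples, the unitary groups of operator algebras, which carry bi-invariant metrics. We treat these groups by determining their representations.

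A *representation* of a topological group is a strongly continuous unitary representation, with no separability assumption. A set $\mathcal Q$ is a *Kazhdan set* if, for some $\epsilon>0$, we have $\sup_{g\in\mathcal Q}\|\pi(g)\xi-\xi\|\ge\epsilon\|\xi\|$ in every representation without nonzero fixed vectors. Property (T) means that there is a compact Kazhdan set. The unitary group $U(A)$ and its identity component $U_0(A)$ carry the norm topology unless we say otherwise.

### Previous results

- Kirillov [K] and Olshanski [O] classified the representations of the unitary group of the compact operators, and of $U(\ell^2)$ in the strong topology. Pickrell [Pi] treated the *separable* representations of $U(\ell^2)$ in the norm topology. See the survey [N].
- The problem for general C\*-algebras was raised by Paterson [Pa]. Neeb and Seppänen [NS] treated norm-continuous irreducible representations for $M_n(C(X))$. Beltiţă and Neeb [BN1, BN2] and Nessonov [Ne] constructed and decomposed tensor representations for other algebras.
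- Enomoto and Izumi [EI] classified the indecomposable characters for II₁ factors, simple AF algebras and certain algebras of tracial rank zero. They conjectured a formula for general simple unital C\*-algebras.
- Bekka [B1] proved property (T) for $U(\ell^2)$ in the strong topology and left the norm topology open. Pestov [Pe, §3] repeated this question. He also asked whether property (T) of $U(M)$ is linked in any way to the Connes–Jones property (T) of a von Neumann algebra $M$. Negative results for various unitary groups appear in [Pe, AM].

### New results

Call a C\*-algebra *admissible* if it is unital, has real rank zero, and has no nonzero finite-dimensional representation. This class contains every von Neumann algebra without finite type I summand. It also contains every infinite-dimensional simple unital algebra of real rank zero, such as the Calkin, Cuntz, UHF and irrational rotation algebras.

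For $p,q\ge0$, a *$(p,q)$-space* is a Hilbert space $H$ with mutually commuting unital \*-representations $\lambda_1,\dots,\lambda_p$ of $A$ and $\rho_1,\dots,\rho_q$ of $A^{\rm op}$. It carries the norm-continuous representation
$$\pi_H(u)=\lambda_1(u)\cdots\lambda_p(u)\,\rho_1(u^*)\cdots\rho_q(u^*).\tag{1.1}$$
A vector $\xi$ is *$(i,j)$-central* if $\lambda_i(a)\xi=\rho_j(a)\xi$ for all $a\in A$. It is *traceless* if it is orthogonal to the $(i,j)$-central vectors for all $i,j$.

A *$(p,q)$-module* is a $(p,q)$-space with a unitary representation of $\Sigma=S_p\times S_q$ that permutes the actions. Equivalently, it is a unital representation of
$$C_{p,q}(A)=\big(A^{\otimes p}\otimes (A^{\rm op})^{\otimes q}\big)\rtimes\Sigma,$$
where the tensor products are maximal. Let $\mathcal F(H)$ be the subrepresentation of $\pi_H$ on the $\Sigma$-fixed traceless vectors.

**Theorem A.** *Let $A$ be admissible and $G=U_0(A)$.*

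1. *Every representation of $G$ is equivalent to $\bigoplus_{p,q\ge0}\mathcal F(H_{p,q})$ for some $(p,q)$-modules $H_{p,q}$.*
2. *For $(p,q)$-modules $H,H'$, restriction is a bijection from bounded module maps $H\to H'$ to bounded intertwiners $\mathcal F(H)\to\mathcal F(H')$. There are no nonzero intertwiners between different bidegrees.*
3. *If $A$ is a von Neumann algebra, the representation in (1) is continuous for the strong topology of $G$ if and only if all the actions $\lambda_i,\rho_j$ are normal.*

Thus every representation is a direct sum of norm-continuous ones, and the unitary dual of $G$ is the disjoint union of the spectra of the algebras $C_{p,q}(A)$. For a von Neumann algebra, the normal modules of bidegree $(1,1)$ are Connes' correspondences.

Consider the following condition on a class of Hilbert $A$-bimodules.

**(Gap)** There are a finite $F\subset A$ and $\kappa>0$ such that $\sum_{a\in F}\|a\xi-\xi a\|^2\ge\kappa\|\xi\|^2$ whenever $\xi$ is orthogonal to the central vectors of a bimodule in the class.

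For all bimodules, (Gap) restates the *strong property (T)* of Leung and Ng [LN], a version of Bekka's property (T) for C\*-algebras [B2]. For the normal bimodules of a II₁ factor, it is equivalent to the Connes–Jones property (T) [CJ, Proposition 1].

**Theorem B.**

1. *For admissible $A$, the group $U_0(A)$ has property (T) if and only if $A$ has strong property (T).*
2. *If $A$ is admissible and has no tracial state, then $U_0(A)$ has a finite Kazhdan set. In particular, $U(\ell^2)$ has property (T) in the norm topology, as does the unitary group of every properly infinite von Neumann algebra.*
3. *A II₁ factor $M$ has property (T) if and only if $U(M)$, with the strong topology, has property (T).*

A *character* is a continuous normalized positive definite class function. The extreme characters are called *indecomposable*.

**Theorem C.** *For admissible $A$, every indecomposable character of $U(A)$ has the form*
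$$\chi(u)=\psi(u)\prod_{i=1}^p\tau_i(u)\prod_{j=1}^q\overline{\tau'_j(u)},$$
*where $\tau_i,\tau_j'$ are extreme tracial states and $\psi:U(A)/U_0(A)\to\mathbb T$ is a homomorphism.*

Theorem A does not extend verbatim beyond real rank zero, because the de la Harpe–Skandalis determinant can produce further representations. We do not treat that case.

The main difficulty is automatic norm continuity, proved in §§3–5. On the vectors fixed by the unitary group of a small corner, we construct a Casimir-type operator that commutes with the unitary group of the complementary corner. We then shrink the small corner to zero with uniform estimates.

## 2. Preliminaries

Throughout, $A$ is admissible and $G=U_0(A)$. We use these published results.

- **(R1)** [BP] Corners of $A$ have real rank zero: their self-adjoint elements of finite spectrum are dense among their self-adjoint elements.
- **(R2)** [L1] In a unital algebra $B$ of real rank zero, the unitaries of finite spectrum are dense in $U_0(B)$.
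- **(R3)** [Z] If projections in $A$ satisfy $r\precsim s\oplus\dots\oplus s$, then $r$ is a finite orthogonal sum of projections $\precsim s$.
- **(R4)** [ER] $A$ contains a simple infinite-dimensional AF algebra $D$ with the same unit.
- **(R5)** [L2] The map $U(A)/U_0(A)\to K_1(A)$ is injective. This is used only in §9.

A *partition* is a finite family of projections with sum $1$. An *$n$-frame* is a partition $e_0,e_1,\dots,e_n$ with $e_1\sim\dots\sim e_n$ and $e_0\precsim e_1$. Frames exist for every $n$: the algebra $D$ contains a unital direct sum of matrix algebras of sizes at least $n^2$, and we divide each size by $n$ with remainder. For every $j\ge1$, some unitary conjugate of a frame has its zeroth projection below the original $e_j$.

In §§3–5 we fix a representation $(\pi,K)$ of $G$. For a projection $e$, let $G_e=U_0(eAe)+(1-e)$, and let $P(e)$ be the projection onto the $G_e$-fixed vectors. By the mean ergodic theorem,
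$$P(e)\xi\in\overline{\rm conv}\,\pi(G_e)\xi.\tag{2.1}$$
If $e\perp f$, then $P(e)$ commutes with $\pi(G_f)$ and with $P(f)$. Inner products are linear in the first variable.

## 3. Small corners

The first lemma is a quantitative form of an averaging argument of Olshanski ([O]; see [N, §1]).

**Lemma 3.1.** *For each $\xi\in K$ there are numbers $\epsilon_n(\xi)\to0$ such that, for all mutually orthogonal projections $e_1,\dots,e_n$,*
$$\frac1n\sum_{j=1}^n\|\xi-P(e_j)\xi\|^2\le\epsilon_n(\xi).$$

*Proof.* Let $\|\xi\|=1$ and $0<\epsilon<1$. Choose $m$ such that $\|\pi(g)\xi-\xi\|\le\epsilon$ whenever $\|g-1\|\le4/m$. Put $\theta=(1-1/(4m^2))^{1/2}$ and $W_j=P(e_j)+\theta(1-P(e_j))$.

We claim that for each $\eta$ there is $g\in G_{e_j}$ with $\|g-1\|\le4/m$ and
$$\|\tfrac12(1+\pi(g))\eta\|\le\|W_j\eta\|.\tag{3.1}$$
We may assume that $\eta'=\eta-P(e_j)\eta$ is nonzero. By (2.1), some $u\in G_{e_j}$ has $\|\pi(u)\eta'-\eta'\|>\|\eta'\|$. By (R2) we may take $u$ of finite spectrum. Then $u=g^m$ with $g\in G_{e_j}$ and $\|g-1\|\le4/m$. Hence $\|\pi(g)\eta'-\eta'\|\ge\|\eta'\|/m$, and the parallelogram law gives (3.1).

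Set $\xi_0=\xi$. Successively apply (3.1) to $\eta=W_{j+1}\cdots W_n\xi_{j-1}$ to obtain $g_j$, and put $\xi_j=\frac12(1+\pi(g_j))\xi_{j-1}$. Then
$$\|\xi_n\|\le\|W_1\cdots W_n\xi\|=\|\theta^\nu\xi\|,\qquad \nu=\sum_j(1-P(e_j)).$$
Any product of distinct $g_j$ is within $4/m$ of $1$, because the corners are orthogonal. So $\|\xi_n\|\ge1-\epsilon$, and $\langle(1-\theta^{2\nu})\xi,\xi\rangle\le2\epsilon$. By concavity, $1-\theta^{2\nu}\ge(1-\theta^{2n})\nu/n$. The average in the lemma is therefore at most $2\epsilon/(1-\theta^{2n})$. ∎

Call a net of projections $(f_\alpha)$ *negligible* if $P(f_\alpha)\to1$ strongly. In that case $\pi(g_\alpha)\to1$ strongly for any choice of $g_\alpha\in G_{f_\alpha}$.

**Lemma 3.2.** *If $(f_\alpha)$ is negligible and $h_\alpha=1-f_\alpha$, then $\pi(\exp({\rm i}h_\alpha ah_\alpha))\to\pi(\exp({\rm i}a))$ strongly for every self-adjoint $a\in A$.*

*Proof.* Let $\mathcal N$ be the set of bounded self-adjoint nets $(b_\alpha)$ with $\pi(\exp({\rm i}tb_\alpha))\to1$ strongly for every real $t$. Orbit maps of $\pi$ are uniformly continuous for the norm metric on $G$. Trotter's product formula converges in norm, uniformly on bounded sets. Hence $\mathcal N$ is a real vector space, closed under uniform limits. It is also invariant under conjugation by fixed elements of $G$ and by nets $g_\alpha\in G_{f_\alpha}$.

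We drop the index $\alpha$. Clearly $f$ and $faf$ lie in $\mathcal N$. Differentiating $\exp({\rm i}sa)f\exp(-{\rm i}sa)$ at $s=0$ gives ${\rm i}(haf-fah)\in\mathcal N$. Conjugating by $h+{\rm i}f$ gives $haf+fah\in\mathcal N$. Thus $b=a-hah\in\mathcal N$.

For each $m$, the image under $\pi$ of $(\exp({\rm i}a/m)\exp(-{\rm i}b/m))^m$ converges strongly to $\pi(\exp({\rm i}a))$ along the net. As $m\to\infty$, these products converge to $\exp({\rm i}hah)$ uniformly in $\alpha$. The lemma follows. ∎

## 4. Lipschitz vectors

For $\zeta\in K$ and $a=a^*$ put
$$\ell_\zeta(a)=\sup_{t\ne0}|t|^{-1}\|\pi(\exp({\rm i}ta))\zeta-\zeta\|\in[0,\infty].$$
This is a lower semicontinuous extended seminorm in each of $\zeta$ and $a$. Subadditivity in $a$ follows from Trotter's formula.

Let $\mathcal D$ be the space of vectors $\zeta$ with $\ell_\zeta(a)\le C\|a\|$ for some $C$ and all $a$. For fixed $C$, these vectors form a closed convex $G$-invariant set. By (2.1), $P(f)\mathcal D\subset\mathcal D$ for every projection $f$.

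**Lemma 4.1.** *Let $n\ge3$. Let $V_\mu$ be the irreducible representation of $U(n)$ with highest weight $\mu_1\ge\dots\ge\mu_n$, and put $|\mu|=\max_i|\mu_i|$. Then*
$$|\mu|^2\dim V_\mu^{U(2)}\le2^{n^2+1}\dim V_\mu.$$

*Proof.* The dimension of $V_\mu$ counts Gelfand–Tsetlin patterns: interlacing integer rows of lengths $n,\dots,1$, with top row $\mu$. The dimension of $V_\mu^{U(2)}$ counts the set $X$ of patterns whose two shortest rows vanish. We may assume $X\neq\emptyset$. Then $\mu_1\ge0\ge\mu_n$, so $d=\mu_1-\mu_n\ge|\mu|$.

Deleting entries of $\mu$ one at a time gives interlacing rows down to $(\mu_1,\mu_2,\mu_n)$. Fix these rows, and let $Y$ be the set of their completions to a pattern. With $a=\mu_1-\mu_2$ and $b=\mu_2-\mu_n$,
$$|Y|=\tfrac12(a+1)(b+1)(a+b+2)\ge d^2/2.$$

For $(x,y)\in X\times Y$, the entrywise floor $\lfloor(x+y)/2\rfloor$ is a pattern with top row $\mu$. Together with the parities of the entries of $x+y$, it determines $x+y$. The two shortest rows of $x+y$ determine $y$, and hence $x$. So $|X||Y|\le2^{n^2}\dim V_\mu$. ∎

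**Proposition 4.2.** *The space $\mathcal D$ is dense in $K$.*

*Proof.* Fix a unit vector $\xi$ and $n=2k\ge4$. Below, $C_n$ denotes various constants depending only on $n$.

Let $(e_{ij})_{i,j\le n}$ be matrix units in $A$, and put $h=\sum e_{ii}$ and $N=e_{11}Ae_{11}$. Identify $hAh$ with $M_n\otimes N$, so that $U(n)\subset G_h$. Define the positive contraction
$$T=\int_{U(n)}\pi(u)P(e_{11}+e_{22})\pi(u)^*\,du .$$
By invariance of Haar measure, $T=\int\frac1k\sum_{l=1}^k P\big(u(e_{2l-1,2l-1}+e_{2l,2l})u^*\big)\,du$. Lemma 3.1 gives
$$\|\xi-T\xi\|^2\le\langle(1-T)\xi,\xi\rangle\le\epsilon_k(\xi).\tag{4.1}$$

For a projection $r\in N$, let $\pi_r(u)=\pi(1+(u-1_n)\otimes r)$, a representation of $U(n)$. We have $\pi(u)=\pi_r(u)\pi_{1_N-r}(u)$, and these two representations commute. Also $P(e_{11}+e_{22})\le P_r$, where $P_r$ projects onto the $\pi_r(U(2))$-fixed vectors. Hence
$$T\le\int_{U(n)}\pi_r(u)P_r\pi_r(u)^*\,du.$$
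By Schur's lemma, the right side is the scalar $\dim V_\mu^{U(2)}/\dim V_\mu$ on the $\mu$-isotypic component of $\pi_r$.

Let $x\in M_n$ be self-adjoint and $R=\pi_r(\exp({\rm i}tx))-1$. On that component, $\|R\|\le n|\mu||t|\|x\|$. Lemma 4.1 gives
$$\|RT\|^2\le\|RTR^*\|\le C_nt^2\|x\|^2.$$
Thus $\ell_{T\xi}(x\otimes r)\le C_n\|x\|$. By (R1), the self-adjoint unit ball of $N$ is the closed convex hull of the elements $r-(1_N-r)$. Expanding in a basis of Hermitian matrices, we obtain
$$\ell_{T\xi}(a)\le C_n\|a\|\qquad(a=a^*\in hAh).\tag{4.2}$$

We can choose a net of such systems of matrix units, with $n$ fixed, for which $(1-h_\alpha)$ is negligible. Indeed, take an $nm$-frame with $m$ large. By Lemma 3.1, some $P(e_j)$ with $j\ge1$ almost fixes any prescribed finite set of vectors. Conjugate the frame so that its zeroth projection lies below this $e_j$. Then group the other projections into $n$ groups of $m$.

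Pass to a subnet with $T_\alpha\xi\to\zeta$ weakly. Apply (4.2) to $h_\alpha ah_\alpha$. Lemma 3.2 and weak lower semicontinuity of the norm give $\ell_\zeta(a)\le C_n\|a\|$ for all self-adjoint $a\in A$. By (4.1), $\|\xi-\zeta\|^2\le\epsilon_k(\xi)$. Now let $k\to\infty$. ∎

## 5. Automatic norm continuity

For $a=a^*$, write $\pi(\exp({\rm i}ta))=\exp({\rm i}tL(a))$. By the spectral theorem, every $\zeta\in\mathcal D$ lies in the domain of $L(a)$, and $\|L(a)\zeta\|=\ell_\zeta(a)$.

The orbit map of $\zeta$ is locally Lipschitz, and $\exp({\rm i}ta)\exp({\rm i}tb)-\exp({\rm i}t(a+b))=O(t^2)$. So $a\mapsto L(a)\zeta$ is bounded and real linear. Extend it complex linearly to $A$. For $\zeta,\zeta'\in\mathcal D$, $x\in A$ and $g\in G$ we have
$$\langle L(x)\zeta,\zeta'\rangle=\langle\zeta,L(x^*)\zeta'\rangle,\qquad\pi(g)L(x)\zeta=L(gxg^*)\pi(g)\zeta,\tag{5.1}$$
$$\langle L(x^*x-xx^*)\zeta,\zeta\rangle=\|L(x)\zeta\|^2-\|L(x^*)\zeta\|^2.\tag{5.2}$$

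To check (5.2), write $x=a+{\rm i}b$ with $a,b$ self-adjoint. Put $g_t=\exp({\rm i}ta)$ and $\zeta_t=\pi(g_t)\zeta$. By (5.1), $L(b)\zeta_t$ is continuous in $t$, and
$$\langle L(g_t^*bg_t-b)\zeta,\zeta\rangle=\langle\zeta_t-\zeta,L(b)\zeta_t\rangle+\langle L(b)\zeta,\zeta_t-\zeta\rangle.$$
Divide by $t$ and let $t\to0$. This gives $\langle L([a,b])\zeta,\zeta\rangle=\langle L(b)\zeta,L(a)\zeta\rangle-\langle L(a)\zeta,L(b)\zeta\rangle$, which is (5.2).

Let $f$ be a projection and $h=1-f$. A *resolution* for $f$ is a finite family $x_k\in fAh$ with $\sum x_k^*x_k=h$. Given one, put
$$Q_f(\eta)=\sum_k\big(\|L(x_k)\eta\|^2+\|L(x_k^*)\eta\|^2\big)\qquad(\eta\in P(f)\mathcal D).$$

**Lemma 5.1.** *Suppose $f$ has a resolution, and let $R>0$. There is a projection $Z\le P(f)$, commuting with $\pi(G_h)$, such that*
$$\|(\pi(\exp({\rm i}a))-1)Z\|\le R\|a\|,\qquad \|\eta-Z\eta\|^2\le Q_f(\eta)/R$$
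*for all $a=a^*\in hAh$ and $\eta\in P(f)\mathcal D$.*

*Proof.* Fix $\eta\in P(f)\mathcal D$. Consider the sesquilinear form on $fAh$ given by
$$\beta(x,y)=\langle L(x)\eta,L(y)\eta\rangle+\langle L(y^*)\eta,L(x^*)\eta\rangle.$$
Since $G_f$ fixes $\eta$, (5.1) gives $\beta(vx,vy)=\beta(x,y)$ for $v\in U_0(fAf)$. These unitaries span $fAf$, so $\beta(bx,y)=\beta(x,b^*y)$ for all $b\in fAf$. For two resolutions $(x_k)$ and $(y_l)$ it follows that
$$\sum_k\beta(x_k,x_k)=\sum_{k,l}\beta(x_ky_l^*y_l,x_k)=\sum_{k,l}\beta(y_l,y_lx_k^*x_k)=\sum_l\beta(y_l,y_l).$$
So $Q_f$ does not depend on the resolution. Conjugation by $G_h$ permutes resolutions, and therefore $Q_f$ is $G_h$-invariant.

For $x\in fAh$ we have $L(xx^*)\eta=0$. Thus (5.2) gives $|\langle L(x^*x)\eta,\eta\rangle|\le\beta(x,x)$. If $a=a_+-a_-$ is a self-adjoint contraction in $hAh$, the elements $x_ka_+^{1/2}$, $x_ka_-^{1/2}$ and $x_k(h-|a|)^{1/2}$ together form a resolution. Hence $|\langle L(a)\eta,\eta\rangle|\le Q_f(\eta)$.

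Polarize this inequality and integrate along $\exp({\rm i}ta)$, using the invariance of $Q_f$. For all $a=a^*\in hAh$ and $\eta,\eta'\in P(f)\mathcal D$ we obtain
$$|\langle(\pi(\exp({\rm i}a))-1)\eta,\eta'\rangle|\le\|a\|\,Q_f(\eta)^{1/2}Q_f(\eta')^{1/2}.\tag{5.3}$$

By Proposition 4.2, $Q_f$ is densely defined on $P(f)K$. It is closable because each $L(x)|_{\mathcal D}$ has a densely defined adjoint. Its closure is the form of a positive self-adjoint operator $S$ on $P(f)K$, which commutes with $\pi(G_h)$. Inequality (5.3) extends to the closure. Take $Z=1_{[0,R]}(S)$, extended by zero to $K$. ∎

**Proposition 5.2.** *Every nonzero representation of $G$ has a nonzero norm-continuous subrepresentation.*

*Proof.* Choose a unit vector $\zeta\in\mathcal D$ and $C>0$ with $\|L(x)\zeta\|\le C\|x\|$ for all $x$. For an $n$-frame, put
$$c_{ji}=\sup\{\|L(x)\zeta\|:x\in e_jAe_i,\ \|x\|\le1\}.$$
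Fix $s$ and take contractions $x_i\in e_{i+s}Ae_i$, with indices modulo $n+1$. Then $\|\sum_i\pm x_i\|\le1$ for all signs. Averaging over the signs gives $\sum_ic_{i+s,i}^2\le C^2$. Hence $\sum_{i,j}c_{ji}^2\le(n+1)C^2$.

For $j\ge1$, choose $x_i\in e_jAe_i$ with $x_i^*x_i=e_i$ for each $i\ne j$. This is a resolution for $e_j$. For $g\in G_{e_j}$, (5.1) gives
$$\|L(x_i)\pi(g)\zeta\|\le c_{ji},\qquad\|L(x_i^*)\pi(g)\zeta\|\le c_{ij}.$$
The function $\eta\mapsto\|L(x)\eta\|$ on $\mathcal D$ is convex, and it is lower semicontinuous by (5.1) and the density of $\mathcal D$. So by (2.1) the same bounds hold for $P(e_j)\zeta$. Consequently
$$\frac1n\sum_{j=1}^nQ_{e_j}(P(e_j)\zeta)\le\frac{2(n+1)}nC^2\le4C^2.$$

At least half of these terms are at most $8C^2$. By Lemma 3.1, for large $n$ more than half of the $P(e_j)$ almost fix any prescribed finite set of vectors. We therefore obtain a negligible net $(f_\alpha)$ with $Q_{f_\alpha}(P(f_\alpha)\zeta)\le8C^2$.

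Apply Lemma 5.1 with $R=16C^2$ to get projections $Z_\alpha$, and let $Z$ be a weak operator cluster point. Then $0\le Z\le1$ and $\langle Z\zeta,\zeta\rangle\ge1/2$. By Lemma 3.2, $Z$ commutes with $\pi(\exp({\rm i}a))$ for every self-adjoint $a\in A$, and $\|(\pi(\exp({\rm i}a))-1)Z\|\le R\|a\|$. The range of $1_{[1/4,1]}(Z)$ is the required subrepresentation. ∎

## 6. Separating left and right actions

The next lemma is a bimodule analogue of Popa's local quantization principle [Po].

**Lemma 6.1.** *Let $\xi$ be orthogonal to the central vectors of a Hilbert $A$-bimodule $H$, and let $\epsilon>0$. There is a partition $(r_k)$ with $\sum_k\|r_k\xi r_k\|^2<\epsilon$.*

*Proof.* Let $\|\xi\|=1$. Take an $n$-frame, conjugated so that $\|e_0\xi\|^2\le1/n$. Choose partial isometries $v_a$ with $v_a^*v_a=e_a$, with $v_av_a^*=e_1$ for $a\ge1$, and with $v_0v_0^*\le e_1$. Put $N=e_1Ae_1$ and $\xi_a=v_a\xi v_a^*$.

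If $\zeta\in e_1He_1$ is $N$-central, then $\tilde\zeta=\sum_{a=0}^nv_a^*\zeta v_a$ is $A$-central. Indeed, for $x\in A$,
$$x\tilde\zeta=\sum_{a,b}v_b^*(v_bxv_a^*)\zeta v_a=\sum_{a,b}v_b^*\zeta(v_bxv_a^*)v_a=\tilde\zeta x.$$
Hence $\sum_{a=0}^n\xi_a$ is orthogonal to the $N$-central vectors. So the $N$-central part of $\eta=\sum_{a=1}^n\xi_a$ has norm at most $\|\xi_0\|\le1$. By the mean ergodic theorem, there is a random unitary $w\in N$, taking finitely many values, with $\|\mathbb E\,w^*\eta w\|\le2$. Multiply $w$ by an independent uniform scalar in $\mathbb T$.

Let $w_1,\dots,w_n$ be independent copies of $w$, and put $y_a=w_a^*v_a$. Let $\gamma$ be a primitive $n$th root of unity. Then
$$r_0=e_0,\qquad r_k=\frac1n\sum_{a,b=1}^n\gamma^{k(a-b)}y_a^*y_b\quad(1\le k\le n)$$
is a partition, and
$$\sum_{k=1}^n\|r_k\xi r_k\|^2=\frac1n\sum_{a-b+c-d\equiv0\ (n)}\langle y_a^*y_b\,\xi\,y_c^*y_d,\xi\rangle.$$
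Because of the random scalars, only two kinds of terms have nonzero expectation. The terms with $a=b$ and $c=d$ contribute at most $1/n$. The terms with $a=d\ne b=c$ contribute
$$\frac1n\sum_{a\ne b}\langle\mathbb E\,w^*\xi_bw,\ \mathbb E\,w^*\xi_aw\rangle\le\frac1n\|\mathbb E\,w^*\eta w\|^2\le\frac4n.$$
So some outcome has $\sum_{k=0}^n\|r_k\xi r_k\|^2\le6/n$. ∎

A partition $(r_k)$ splits a $(p,q)$-space into orthogonal *cells*, the ranges of the projections $\prod_i\lambda_i(r_{k_i})\prod_j\rho_j(r_{l_j})$. Call a cell *bad* if $k_i=l_j$ for some $i,j$, and *good* otherwise. The component of a vector $\xi$ in the sum of the bad cells satisfies
$$\|\xi_{\rm bad}\|^2\le\sum_{i,j,k}\|\lambda_i(r_k)\rho_j(r_k)\xi\|^2.\tag{6.1}$$

**Corollary 6.2.** *If $\xi\ne0$ is a traceless vector in a $(p,q)$-space $H$, then $\prod_i\lambda_i(r)\prod_j\rho_j(1-r)\,\xi\ne0$ for some projection $r$.*

*Proof.* Apply Lemma 6.1 to the vector $(\xi)_{i,j}$ in the direct sum of the bimodules $(H,\lambda_i,\rho_j)$. By (6.1), $\xi$ has a nonzero component in a good cell of some partition. Take $r=\bigvee_ir_{k_i}$. ∎

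## 7. Proof of Theorem A

Fix a projection $e\in D$ different from $0$ and $1$, and put $f=1-e$. Both $eDe$ and $fDf$ contain arbitrarily many orthogonal equivalent nonzero projections. All nonzero projections of $D$ are full in $A$.

### The top space

For given $p,q$, let $\mathcal A$ be the algebraic tensor product of $p$ copies of $A$ and $q$ copies of $A^{\rm op}$. Put $\varepsilon=e^{\otimes p}\otimes f^{\otimes q}$. Let $\mathsf E:\mathcal A\to\mathcal A$ be averaging over $\Sigma$, and let $\mathcal T=\mathsf E(\varepsilon\mathcal A\varepsilon)$. By polarization, the \*-algebra $\mathcal T$ is spanned by the tensors $x^{\otimes p}\otimes y^{\otimes q}$ with $x\in eAe$ and $y\in fAf$.

Let $r\le\varepsilon$ be the tensor product of $p$ orthogonal nonzero projections of $eDe$ and $q$ orthogonal nonzero projections of $fDf$. Then $r\sigma(r)=0$ for $1\ne\sigma\in\Sigma$. By fullness, there are finitely many $w_k\in\mathcal Ar$ with $\sum w_kw_k^*=1$. Hence
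$$\sum_kw_k\,\sigma(w_k^*)=\delta_{\sigma,1}1.\tag{7.1}$$
For $z\in\mathcal A\varepsilon$ we have $\mathsf E(w_k^*z)\in\mathcal T$. Expanding the averages and using (7.1) gives
$$\mathsf E(z^*z)=|\Sigma|\sum_k\mathsf E(w_k^*z)^*\,\mathsf E(w_k^*z).\tag{7.2}$$

For a $(p,q)$-module $H$, let $\Pi$ be the projection onto the $\Sigma$-fixed vectors, and put $H_{\rm top}=\varepsilon\Pi H$. By (7.1),
$$|\Sigma|\sum_kw_k\Pi w_k^*=1.\tag{7.3}$$
Since $\Pi w_k^*H\subset H_{\rm top}$, the space $H_{\rm top}$ generates $H$ as an $\mathcal A$-module.

The projection $\lambda_i(e)\rho_j(f)$ kills $(i,j)$-central vectors, so $H_{\rm top}\subset\mathcal F(H)$. The derivative of $\pi_H$ is $L=\sum\lambda_i-\sum\rho_j$. Therefore $L(s)\le p$ for every projection $s$, and $H_{\rm top}$ is the eigenspace of $L(e)$ in $\mathcal F(H)$ for the eigenvalue $p$.

### Norm-continuous representations

For a norm-continuous representation $(\pi,K)$, the derivative $L:A\to B(K)$ is a bounded \*-preserving Lie homomorphism. For a projection $s$, the operator $L(s)$ has integer spectrum, because $t\mapsto\exp({\rm i}ts)$ factors through $\mathbb T$.

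The next proof uses the familiar principle of holomorphic induction, that a representation is determined by its highest weight space (compare [NS]).

**Proposition 7.1.** *Let $\pi\neq0$ be norm-continuous, with $L(1)$ equal to a scalar $c$. Put $p=\max\operatorname{spec}L(e)$ and $q=p-c$. Then $p,q\ge0$, and some nonzero subrepresentation of $\pi$ embeds in $\mathcal F(H)$ for a $(p,q)$-module $H$.*

*Proof.* Let $V$ be the $p$-eigenspace of $L(e)$. It is invariant under $L(eAe+fAf)$. It is killed by $L(eAf)$, because $[e,x]=x$ for $x\in eAf$.

*Step 1: signs.* If $v\in eAf$ is a partial isometry and $\eta\in V$, then
$$\langle L(vv^*-v^*v)\eta,\eta\rangle=\|L(v^*)\eta\|^2\ge0.$$
So $L(r)\ge L(s)$ on $V$ whenever $r\le e$ and $s\le f$ are equivalent projections.

Choose $m>\|L\|$ and orthogonal equivalent nonzero projections $s_1,\dots,s_m\in fDf$. If $r\le e$ and $r\precsim s_1$, then $r$ has $m$ orthogonal copies below $f$. Hence $mL(r)\ge-\|L\|$ on $V$, and integrality gives $L(r)\ge0$ on $V$. By (R3), this holds for every projection $r\le e$. Symmetrically, $L(s)\le0$ on $V$ for every projection $s\le f$. In particular $p,q\ge0$.

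*Step 2: a polynomial.* Let $B=eAe\oplus(fAf)^{\rm op}$, and let $\Lambda(x,y)=(L(x)-L(y))|_V$. This is a bounded \*-preserving Lie homomorphism on $B$. It sends projections to operators with nonnegative integer spectrum. Moreover $\Lambda(e,0)=p$ and $\Lambda(0,f)=q$.

For $b$ near $1$, put $\Theta(b)=\exp\Lambda(\log b)$. This map is holomorphic and \*-preserving. It is locally multiplicative by the Baker–Campbell–Hausdorff formula. If $b=\sum b_kr_k$ for real numbers $b_k$ and a partition $(r_k)$ in $B$, then
$$\Theta(1+tb)=\prod_k(1+tb_k)^{\Lambda(r_k)}$$
is a polynomial in $t$ of degree at most $p+q$. By (R1), the higher Taylor terms of $\Theta$ at $1$ vanish on all self-adjoint elements, and so vanish identically.

Thus $\Theta$ extends to a polynomial map on $B$. By the identity theorem it is multiplicative, \*-preserving, and homogeneous of bidegree $(p,q)$. Polarization gives a unital \*-homomorphism $\tilde\Theta:\mathcal T\to B(V)$ with $\tilde\Theta(x^{\otimes p}\otimes y^{\otimes q})=\Theta(x,y)$.

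*Step 3: the module.* Fix a unit vector $\eta\in V$, and define
$$\omega(z)=\langle\tilde\Theta(\mathsf E(\varepsilon z\varepsilon))\eta,\eta\rangle\qquad(z\in\mathcal A).$$
This functional is $\Sigma$-invariant, and it is positive by (7.2). Since $\mathcal A$ is spanned by unitaries, its GNS representation is by bounded operators. We obtain a $(p,q)$-module $H$ whose cyclic vector $\Omega$ lies in $H_{\rm top}$.

*Step 4: matrix coefficients.* A unitary $u$ near $1$ has a block Gauss decomposition
$$u=(1+y)(x+d)(1+z).$$
Here $y\in fAe$, $z\in eAf$, $x=eue$, and $d$ is the inverse of $fu^*f$ in $fAf$. The map $g\mapsto\exp L(\log g)$ is locally multiplicative on $A$, and $L(z)\eta=L(y)^*\eta=0$. Therefore
$$\langle\pi(u)\eta,\eta\rangle=\langle\Theta(eue,fu^*f)\eta,\eta\rangle=\langle\pi_H(u)\Omega,\Omega\rangle.$$
The outer expressions are real analytic on the connected group $G$, so they agree everywhere. Hence $\eta$ and $\Omega$ generate equivalent representations. ∎

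**Lemma 7.2.** *For every $(p,q)$-module $H$, the space $H_{\rm top}$ generates the representation $\mathcal F(H)$.*

*Proof.* Suppose that the subrepresentation generated by $H_{\rm top}$ has a nonzero complement in $\mathcal F(H)$. On this complement, $p'=\max\operatorname{spec}L(e)<p$. By Proposition 7.1, the complement has a nonzero subrepresentation on which $L(r)\le p'$ for every projection $r$. By Corollary 6.2, a nonzero vector of that subrepresentation has a nonzero component in the $p$-eigenspace of some $L(r)$. This is a contradiction. ∎

### Completion of the proof

*Part (2).* Let $H,H'$ be $(p,q)$-modules, and let $T:\mathcal F(H)\to\mathcal F(H')$ be an intertwiner. It maps $H_{\rm top}$ into $H'_{\rm top}$. There it intertwines $x^{\otimes p}\otimes y^{\otimes q}$ for $x\in U_0(eAe)$ and $y\in U_0(fAf)$. By analytic continuation the same holds for all $x\in eAe$ and $y\in fAf$. So $T$ intertwines $\mathcal T$ on the top spaces.

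Define the bounded operator $\tilde T=|\Sigma|\sum_kw_kT\Pi w_k^*$. For $z\in\mathcal A\varepsilon$ and $\xi\in H_{\rm top}$, (7.3) gives
$$\tilde Tz\xi=|\Sigma|\sum_kw_kT\,\mathsf E(w_k^*z)\xi=|\Sigma|\sum_kw_k\mathsf E(w_k^*z)T\xi=zT\xi.$$
Since $H_{\rm top}$ generates $H$, the operator $\tilde T$ is the unique module map that agrees with $T$ on $H_{\rm top}$. By Lemma 7.2 it extends $T$.

Now let $H'$ have a different bidegree $(p',q')$. If there is a nonzero intertwiner, the action of the scalars gives $p-q=p'-q'$. Taking adjoints if necessary, assume $p>p'$. Then the intertwiner kills $H_{\rm top}$, so it is zero by Lemma 7.2.

*Part (1).* By (2), every subrepresentation of $\mathcal F(H)$ is $\mathcal F(H')$ for a submodule $H'$. A norm-continuous representation splits into eigenspaces of $L(1)$. So Propositions 5.2 and 7.1 show that every nonzero representation contains a nonzero $\mathcal F(H')$. Zorn's lemma finishes the proof.

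*Part (3).* Normal actions clearly make (1.1) continuous for the strong topology. Conversely, suppose $\mathcal F(H)$ is continuous for that topology, and let $\eta\in H_{\rm top}$. On the self-adjoint unit ball, $\langle L(a)\eta,\eta\rangle$ is a uniform limit of the strongly continuous functions $({\rm i}t)^{-1}\langle(\pi_H(\exp({\rm i}ta))-1)\eta,\eta\rangle$. So this functional is normal. Hence so are
$$\langle\lambda_i(a)\eta,\eta\rangle=\tfrac1p\langle L(eae)\eta,\eta\rangle,\qquad\langle\rho_j(a)\eta,\eta\rangle=-\tfrac1q\langle L(faf)\eta,\eta\rangle.$$
The normal part of each action is $\mathcal A$-invariant and contains $H_{\rm top}$. It is therefore all of $H$. ∎

## 8. Proof of Theorem B

### Algebras without traces

Suppose $A$ has no tracial state. Since $G$ spans $A$, weak\* compactness gives a finite $F\subset G$ such that no state is invariant under conjugation by $F$. By lower semicontinuity, there is $\kappa>0$ with
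$$\sum_{u\in F}\|\varphi(u^*\cdot u)-\varphi\|^2\ge4\kappa$$
for every state $\varphi$.

Let $\xi$ be a unit vector in a $(p,q)$-module with $p\ge1$, and put $\varphi=\langle\lambda_1(\cdot)\xi,\xi\rangle$. Then $\|\varphi(u^*\cdot u)-\varphi\|\le2\|\pi_H(u)\xi-\xi\|$. If $p=0<q$, use $\rho_1$ instead. Summing over the decomposition in Theorem A, we get
$$\sum_{u\in F}\|\pi(u)\xi-\xi\|^2\ge\kappa\|\xi\|^2$$
in every representation without nonzero fixed vectors. This proves (2).

For $A=B(\ell^2(\mathbb F_2))$, we may take $F$ to be the left translations by the two free generators. An invariant state would restrict to an invariant mean on $\ell^\infty(\mathbb F_2)$.

### From the algebra to the group

Assume (Gap) for all bimodules in case (1), or for normal bimodules in case (3). Let $\mathcal B$ be the C\*-completion of the algebraic tensor product $A\otimes A^{\rm op}$ defined by that class of bimodules. The element
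$$\Delta=\sum_{a\in F}|a\otimes1-1\otimes a|^2$$
has spectrum in $\{0\}\cup[\kappa,\infty)$. So $E=1_{\{0\}}(\Delta)$ belongs to $\mathcal B$. In each bimodule of the class, $E$ is the projection onto the central vectors.

If a state $\omega$ of $\mathcal B$ has $\omega(E)=0$, then its GNS vector is orthogonal to all central vectors, since these lie in $\ker\Delta$. Such states form a weak\* compact set. By Lemma 6.1, for each $n\ge0$ there is a finite nonempty set $\mathcal P_n$ of partitions with the following property. For every positive functional $\omega$ with $\omega(E)=0$, some $(r_k)\in\mathcal P_n$ satisfies
$$\omega\Big(\sum_kr_k\otimes r_k\Big)\le\tfrac14\,16^{-n-1}\|\omega\|.\tag{8.1}$$

Put $t_n=3\cdot2^{-n}$, and define
$$\mathcal Q_n=\Big\{\sum_k\exp({\rm i}\theta_k)r_k:(r_k)\in\mathcal P_n,\ |\theta_k|\le t_n\Big\},\qquad\mathcal Q=\overline{\bigcup_n\mathcal Q_n\cdots\mathcal Q_0}.$$
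Each $\mathcal Q_n$ is norm compact, contains $1$, and lies within $t_n$ of $1$. Since $\sum t_n<\infty$, the set $\mathcal Q$ is norm compact. We show that it is a Kazhdan set.

Let $\pi=\bigoplus\mathcal F(H_{p,q})$ have no nonzero fixed vector, so that $H_{0,0}=0$. In case (3) the modules are normal, by Theorem A(3). Let $K_n$ be the sum of the components with $4^n\le p+q<4^{n+1}$. For $\eta=(\eta_{p,q})\in K_n$, define a positive functional on $\mathcal B$ by
$$\omega(a\otimes b)=\sum_{p,q}\sum_{i,j}\langle\lambda_i(a)\rho_j(b)\eta_{p,q},\eta_{p,q}\rangle.$$
It has norm at most $16^{n+1}\|\eta\|^2$. Since each $\eta_{p,q}$ is traceless, $\omega(E)=0$. By (8.1) and (6.1), some $(r_k)\in\mathcal P_n$ has $\|\eta_{\rm bad}\|^2\le\|\eta\|^2/4$.

Let $T$ be the average of the action of $\sum_k\exp({\rm i}\theta_k)r_k$, with the $\theta_k$ independent and uniform in $[-t_n,t_n]$. On a cell of $H_{p,q}$, this average is the scalar
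$$\prod_k\frac{\sin(m_kt_n)}{m_kt_n},\qquad m_k=\#\{i:k_i=k\}-\#\{j:l_j=k\},$$
where factors with $m_k=0$ equal $1$. On a good cell, $\sum m_k^2\ge\sum|m_k|=p+q\ge4^n$. The inequality $(\sin x/x)^2\le(1+x^2/3)^{-1}$ bounds the square of the scalar by $(1+4^nt_n^2/3)^{-1}=1/4$. Hence
$$\|T\eta\|^2\le\|\eta_{\rm bad}\|^2+\tfrac14\|\eta\|^2\le\tfrac12\|\eta\|^2.$$

Now let $\xi$ be any unit vector. Successively choose such an average $T_n$ for the $K_n$-component of $T_{n-1}\cdots T_0\xi$. Each $T_n$ is a contraction that preserves every $K_m$. Therefore $\limsup_n\|T_n\cdots T_0\xi\|^2\le1/2$, and some average of $\pi(\mathcal Q)\xi$ has norm less than $3/4$. It follows that
$$\sup_{g\in\mathcal Q}\|\pi(g)\xi-\xi\|\ge\tfrac14.$$

### From the group to the algebra

In any bimodule, $G$ acts by $\xi\mapsto u\xi u^*$, and the fixed vectors are the central vectors. Suppose $\mathcal Q$ is a norm compact Kazhdan set with constant $\epsilon$. Then a finite $\epsilon/4$-net $F\subset\mathcal Q$ satisfies (Gap) with $\kappa=\epsilon^2/4$. This completes (1).

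For (3), suppose (Gap) fails for the normal bimodules of $(M,\tau)$. Then there is a net of unit vectors $\xi_\alpha$ in normal bimodules, orthogonal to the central vectors, with $\|a\xi_\alpha-\xi_\alpha a\|\to0$ for all $a\in M$.

By uniqueness of the tracial state, the normal states $\langle a\xi_\alpha,\xi_\alpha\rangle$ and $\langle\xi_\alpha a,\xi_\alpha\rangle$ converge weakly to $\tau$. Convex combinations of these pairs of states are realized by direct sums of bimodules. By Day's convexity argument, we may therefore assume that both converge to $\tau$ in norm.

Then, uniformly in $u,v\in U(M)$,
$$\|u\xi_\alpha-\xi_\alpha u\|\le\|v\xi_\alpha-\xi_\alpha v\|+2\|u-v\|_2+o(1).$$
Strongly compact subsets of $U(M)$ are totally bounded in $\|\cdot\|_2$. So the $\xi_\alpha$ are almost invariant uniformly on each of them, and none of them is a Kazhdan set. ∎

## 9. The full unitary group and its characters

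### Representations of $U(A)$

Let $\pi$ be a representation of $U(A)$, and write $\pi|_G=\bigoplus\mathcal F(H_{p,q})$. Formula (1.1) extends $\pi|_G$ to a representation $\pi_0$ of $U(A)$. The operator $\psi(u)=\pi_0(u)^*\pi(u)$ commutes with $\pi(G)$. By Theorem A(2) it comes from module maps, so it also commutes with $\pi_0(U(A))$. Thus
$$\pi=\pi_0\psi,\tag{9.1}$$
where $\psi$ is a representation of the discrete group $U(A)/U_0(A)$ by module automorphisms. This extends the classification to $U(A)$.

### Fixed vectors

Let $H$ be a $(p,q)$-space. For a perfect matching $\mathfrak m$ of the left actions with the right actions, let $H_{\mathfrak m}$ be the space of vectors that are central for every pair in $\mathfrak m$. There are no such matchings unless $p=q$.

**Lemma 9.1.** *(a) The spaces $H_{\mathfrak m}$ span a dense subspace of the $G$-fixed vectors of $\pi_H$.*

*(b) Let $\lambda$ be a left action and $\rho,\rho'$ right actions, all mutually commuting. Then $(\lambda,\rho)$-central vectors are orthogonal to $(\lambda,\rho')$-central vectors.*

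*Proof.* (a) We use induction on $p+q$. The case $p=q=0$ is trivial. Let $\xi$ be fixed and orthogonal to every $H_{\mathfrak m}$. The $(i,j)$-central vectors form a $(p-1,q-1)$-space. By induction, the projection of $\xi$ onto this space is zero. So $\xi$ is traceless.

If $\xi\ne0$, Corollary 6.2 gives a nonzero component of $\xi$ on which $L(r)=p$ and $L(1-r)=-q$. Since $\xi$ is fixed, this forces $p=q=0$.

(b) Let $\zeta,\zeta'$ be unit vectors of the two kinds. Let $(e_{ab})$ be matrix units for an $n$-frame, and put $t=\sum_{a,b}\lambda(e_{ab})\rho'(e_{ba})$. Then $t=t^*$, and
$$t\zeta'=n\lambda(1-e_0)\zeta',\qquad t\zeta=\sum_{a,b}\rho(e_{ab})\rho'(e_{ba})\zeta.$$
The last operator is a partial isometry, so $|\langle\lambda(1-e_0)\zeta,\zeta'\rangle|\le1/n$. The state $\langle\lambda(\cdot)\zeta,\zeta\rangle$ is tracial, so $\|\lambda(e_0)\zeta\|^2\le1/n$. Let $n\to\infty$. ∎

### Proof of Theorem C

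Let $(\pi,\xi)$ be the GNS representation of the function $\chi(uv^{-1})$ on $U(A)\times U(A)=U(A\oplus A)$. It is irreducible because $\chi$ is indecomposable, and the diagonal subgroup fixes $\xi$.

Apply (9.1) to the admissible algebra $A\oplus A$. By (R5), $\psi$ has abelian image. It therefore commutes with $\pi$ and is scalar. Dividing $\chi$ by $\psi(\cdot,1)$, we may assume that $\chi(u)=\langle\pi_0(u,1)\xi,\xi\rangle$.

Split each module using the images of the central projections of $A\oplus A$. On each resulting piece, every action factors through one of the two copies of $A$. Call that copy its *colour*. The component of $\xi$ in each piece is fixed by the diagonal copy of $G$. By Lemma 9.1, it is an orthogonal sum of vectors $\xi_{\mathfrak m}\in H_{\mathfrak m}$. Tracelessness over $A\oplus A$ shows that $\xi_{\mathfrak m}=0$ unless every pair in $\mathfrak m$ has two different colours.

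If $\mathfrak m\ne\mathfrak m'$, some $\lambda_i$ is matched with $\rho_j$ in $\mathfrak m$ and with a different $\rho_{j'}$ in $\mathfrak m'$. The vector $\pi_0(u,1)\xi_{\mathfrak m}$ is $(\lambda_i,\rho_j\circ\beta)$-central for some inner automorphism $\beta$. By Lemma 9.1(b), it is orthogonal to $\xi_{\mathfrak m'}$. Thus, summing over all pieces and matchings,
$$\chi(u)=\sum\langle\pi_0(u,1)\xi_{\mathfrak m},\xi_{\mathfrak m}\rangle.$$

On a given piece, let $\mathcal C$ be the C\*-algebra generated by the actions of the first colour. On $\xi_{\mathfrak m}$, each such action agrees with an action that commutes with $\mathcal C$. So $\xi_{\mathfrak m}$ defines a trace on $\mathcal C$, and each summand is a multiple of a character. By indecomposability, $\chi(u)=\tau(\pi_0(u,1))$ for some piece and some tracial state $\tau$ of its algebra $\mathcal C$.

The tracial states with this property form a closed face, so we may take $\tau$ extreme. Its GNS algebra is then a finite factor generated by the commuting images of the individual actions. Each of these images generates a factor, and $\tau$ is the product of their traces. Evaluating $\tau$ on (1.1) gives the stated formula. ∎
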